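\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\II}{\mathit{II}}
\newtheorem{thmm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\begin{document}

\begin{center}
{\Large\bf Holomorphic Vertex Operator Algebras of Small Corank}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The corank of a strongly rational, holomorphic vertex operator algebra $V$ is $d=c-l$, where $c$ is the central charge and $l$ is the Lie rank of $V_1$. We extend the structure theory known for $c\leq 24$ to the range $d\leq 24$, with $c$ arbitrary. If $d<24$ we prove that a sequence of inner cyclic orbifolds turns $V$ into a lattice theory, and that the Heisenberg commutant of $V$ belongs to a finite list which is independent of $c$. If $d=24$ the only new possibility comes from theories of Moonshine type. We also show that the possible coranks are exactly $0$, $8$, $12$ and the integers $d\geq 14$, and we determine all $V$ with $d\leq 13$.
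\end{abstract}

\section{Introduction}

Niemeier's enumeration of the positive-definite, even, unimodular lattices stops at rank $24$ for a good reason: in rank $32$ there are more than $10^9$ of them [Ki]. Nevertheless the lattices of higher rank are under control. There are finitely many of each rank, and any two of the same rank are joined by a chain of Kneser neighbors. For holomorphic vertex operator algebras, where orbifolds take the place of neighbors, the corresponding assertions are conjectures ([H1], [MR1], [MR2]).

Let $V$ be strongly rational and holomorphic of central charge $c$, and let $l$ be the rank of the reductive Lie algebra $V_1$. Dong and Mason [DM1] proved that $V$ is a lattice theory if $c=8$ or $16$, and that if $c=24$ then either $V$ is a lattice theory or $V_1$ is semisimple (possibly $0$) with $l<24$. The case $c=24$, $V_1\neq0$ has since been settled. There are $70$ such theories, as predicted by Schellekens [Sch], and each is a cyclic orbifold of the Leech lattice theory (see [EMS], [LS], [H2], [MS], [ELMS], [BLS]). Whether the Moonshine module $V^\natural$ is the only theory with $c=24$ and $V_1=0$ is the uniqueness conjecture of [FLM].

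Much less is known for $c\geq32$. The equality $l=c$ characterizes lattice theories [DM2], and there is a Schellekens-type list of root systems for the special class of balanced theories with $c=32$ [AMM]. M\"oller and Rayhaun [MR1] have proposed to classify the theories with $c=32$ according to their Heisenberg commutant, that is, the commutant $W$ of a Cartan subalgebra of $V_1$. We call $W$ the {\em core} of $V$. Its central charge is the {\em corank}
$$d=c-l,$$
and $V$ is recovered from $W$ by gluing on a lattice from a prescribed genus (see (\ref{glue}) below).

In this paper we replace the hypothesis $c\leq24$ by the weaker hypothesis $d\leq24$. By an {\em inner cyclic orbifold} of $V$ we mean the orbifold, in the sense of [EMS], by an automorphism $\exp(2\pi i h_0)$ of finite order with $h$ in a Cartan subalgebra of $V_1$. In the following statements $V$ is strongly rational and holomorphic, of any central charge. Unitarity is not assumed.

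\begin{thmm}\label{t1}
Suppose that $d\leq24$. Then a finite sequence of inner cyclic orbifolds turns $V$ into one of the following:

(a) A lattice theory $V_N$, with $N$ even and unimodular.

(b) A tensor product $X\otimes V_N$, where $X$ is holomorphic of central charge $24$ and $X_1=0$. In this case $d=24$, and the core of $V$ is the fixed-point subalgebra of a finite abelian group of automorphisms of $X$.

If $d<24$ then (a) holds, and the sequence can be chosen so that the Lie rank increases at every step.
\end{thmm}

\begin{thmm}\label{t2}
Up to isomorphism, only finitely many vertex operator algebras occur as the core of some $V$ with $d<24$, and each has a finite automorphism group. In particular, for every $c$ there are only finitely many $V$ with $l>c-24$.
\end{thmm}

\begin{thmm}\label{t3}
(a) The integers which occur as the corank of some $V$ are $0$, $8$, $12$ and all $d\geq14$.

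(b) If $d=8$, the core of $V$ is $V_{\sqrt2E_8}^+$. If $d=12$, it is $V_{\sqrt2D_{12}^+}^+$ or $V_{K_{12}}^\tau$. Here $K_{12}$ is the Coxeter--Todd lattice and $\tau$ lifts a fixed-point-free isometry of order $3$ acting trivially on $K_{12}^*/K_{12}$.
\end{thmm}

Thus the inequality $l>c-8$ already forces $V$ to be a lattice theory. For $c=32$, Theorems \ref{t1} and \ref{t2} establish the two conjectures mentioned above for all theories with $l\geq9$. The bound $d<24$ in the last sentence of Theorem \ref{t1} is optimal, because every inner cyclic orbifold of $V^\natural\otimes V_N$ is again of the form $V^\natural\otimes V_{N'}$. When $c=24$ and $V_1\ne0$ the core is the fixed-point subalgebra of a lattice theory. We will see that this fails in general, so that the iteration in Theorem \ref{t1} is needed.

Two things are left open. We do not prove the FLM conjecture, which says precisely that $X\cong V^\natural$ in case (b). And for $14\leq d\leq23$ we obtain a finite recursion which produces every core (Proposition \ref{rec}), but we do not list the results.

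The classification for $c=24$ is an input to our proofs. Gluing on a lattice in order to reach central charge $24$ is a known device ([H2], [HM], [Ra]). In our situation it is not directly available, since the fusion group of $W$ may need too many generators. We get around this by passing to a maximal simple current extension of $W$. A Borcherds product of singular weight then either supplies the required lattice or gives a contradiction. For the relation between such products and the theories with $c=24$, see [DSW] and [SWW].

Section 2 contains the background. The three theorems are proved in Section 3. Section 4 gives a direct description of the cores with $d\leq21$, the counterexample just mentioned, and an application to unitarity.

\section{Preliminary results}

A vertex operator algebra is {\em strongly rational} if it is simple, rational, $C_2$-cofinite, self-contragredient and of CFT-type. Holomorphic theories are always assumed to be strongly rational. We call a strongly rational $U$ {\em pointed} if its irreducible modules are simple currents and all of them except $U$ have positive conformal weight. We then write $D(U)$ for the fusion group, $U(\alpha)$ for the module labelled by $\alpha\in D(U)$, and $h(\alpha)$ for its conformal weight.

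The norm of a lattice vector $v$ is $(v,v)$, and a root is a vector of norm $2$. For an even lattice $L$ we set $D(L)=L^*/L$, with quadratic form $(v,v)/2$ modulo $\Z$. A discriminant form is {\em anisotropic} if its quadratic form vanishes only at $0$, and its {\em length} is its minimal number of generators. We use the following known results.

\medskip
(I) ([DM2], [M], [CKLR]; see [HM, Section 4].) Let $U$ be strongly rational. Then $U_1$ is reductive. The commutant $W$ of a Cartan subalgebra $\h$ is strongly rational with $W_1=0$, and up to isomorphism it does not depend on $\h$. We call it the core of $U$. The commutant of $W$ is a lattice theory $V_L$ with $\C\otimes L=\h$. Moreover $U$ is the simple current extension of $W\otimes V_L$ along the graph $H$ of an isomorphism $H_1\to H_2$, where $H_1$ is a group of simple currents of $W$ and $H_2\subset D(L)$. If $U$ is pointed then its Lie rank is at most its central charge, with equality only for lattice theories.

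\medskip
(II) ([EMS, Sections 3 and 4].) Let $U$ be pointed of central charge $c$. Then $c$ is an integer, and $h$ modulo $\Z$ makes $D(U)$ a discriminant form of signature $c$ modulo $8$. We denote the bilinear form by $b$. The functions $\eta^c\ch U(\alpha)$ are the components of a modular form of weight $c/2$ for the Weil representation of $D(U)$. For an isotropic subgroup $I$, the sum
$$U[I]=\bigoplus_{\alpha\in I}U(\alpha)$$
is a pointed vertex operator algebra, unique up to isomorphism, with $D(U[I])=I^\perp/I$. The character group of $I$ acts on it with fixed points $U$.

\medskip
(III) ([H2], [L], [ELMS]; see [BLS, Introduction].) If $V$ is holomorphic with $c=24$ and $0<l<24$, its core is one of ten algebras $V_K^{g}$, where $K$ is a sublattice of the Leech lattice and $g\neq1$ has finite order. Those of central charge at most $13$ are
$$E=V_{\sqrt2E_8}^+,\qquad F=V_{\sqrt2D_{12}^+}^+,\qquad G=V_{K_{12}}^\tau .$$
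They are pointed, with fusion groups $\Z_2^{10}$, $\Z_2^{10}\times\Z_4^2$ and $\Z_3^8$. In each case the automorphism group acts faithfully on the fusion group. The quadratic space $D(E)$ has plus type, and $\Aut E$ is its full orthogonal group ([G], [Sh]).

\medskip
(IV) ([N, Corollary 1.10.2].) A discriminant form $D$ is realized by an even lattice of signature $(s,t)$ whenever $s-t$ is congruent modulo $8$ to the signature of $D$ and $s+t$ exceeds the length of $D$.

\medskip
(V) ([AD], [ADL], [CM], [Sh].) Let $N$ be a positive-definite unimodular lattice of rank $n>0$ without vectors of norm $1$. Then $V_{\sqrt2N}^+$ is pointed, with zero weight one space. Its twisted-type modules have weights $n/16$ and $(n+8)/16$. The other irreducible modules are the two eigenspaces $(\lambda,\pm)$ in $V_{\lambda/\sqrt2+\sqrt2N}$, for $\lambda\in N/2N$. The module $\chi=(0,-)$ has weight $1$. For $\lambda\neq0$ the weight of $(\lambda,\pm)$ is a quarter of the minimal norm in the class $\lambda$. The modules $(\lambda,\pm)$ form the subgroup $\chi^\perp$, the map $(\lambda,\pm)\mapsto\lambda$ is a homomorphism, and $(\lambda,\pm)$ has order at most $2$ if $\lambda$ has even norm.

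\medskip
We also note that if the $p$-torsion of a discriminant form has dimension at least $4$, then it contains a nonzero isotropic element. Indeed, on a subspace of codimension at most $1$ the form takes values in $\frac1p\Z/\Z$, and Chevalley's theorem applies. In particular an anisotropic form has length at most $3$.

The first lemma shows that positivity of weights need not be assumed. For related results see [MR1].

\begin{lem}\label{pointed}
The core $W$ of a pointed vertex operator algebra $U$ is pointed.
\end{lem}

\begin{proof}
Let $Y$ be an irreducible $W$-module. Its monodromy with $H_1$ is a character of $H_1$. Since $D(L)$ is non-degenerate, some $Y\otimes V_{L+\lambda}$ has trivial monodromy with $H$. This module induces to a $U$-module, which is irreducible because $H$ acts freely on the second label. Induction preserves both the categorical and the Frobenius--Perron dimension [CKM], and these equal $1$ for irreducible $U$-modules [EMS]. So $Y$ is a simple current of categorical dimension $1$. By [Hu], the weights define a non-degenerate quadratic form on the fusion group $D$ of $W$, and the $S$-matrix of the characters is $S_{\alpha\beta}=S_{00}e^{-2\pi ib(\alpha,\beta)}$ with $S_{00}\ne0$.

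Let $h_{\min}$ be the least of the $h(\alpha)$, let $a(\alpha)=\dim W(\alpha)_{h_{\min}}$, and let $\hat a$ be the Fourier transform of $a$. The character of $W(\beta)$ is positive at $i/y$. Applying $S$ and letting $y\to\infty$ gives $S_{00}\hat a(\beta)\geq0$. The case $\beta=0$ shows that $S_{00}>0$, so $\hat a\geq0$. By Fourier inversion $a(\alpha)\leq a(0)$, with equality exactly when $\alpha$ is orthogonal to the support of $\hat a$. Hence $h_{\min}=0$, $a(0)=1$, and $J=\{\alpha\mid h(\alpha)=0\}$ is an isotropic subgroup.

All twists and dimensions on $J$ equal $1$, so $\bigoplus_{\alpha\in J}W(\alpha)$ is a simple vertex operator algebra [CKL]. It has no negative weights. Its weight zero states therefore commute, and generate a commutative associative algebra with derivation $L(-1)$. Let $u$ span $W(\alpha)_0$. Since $W(-\alpha)$ is contragredient to $W(\alpha)$, the element $u$ is a unit. So $u^n$ is a nonzero multiple of the vacuum, where $n$ is the order of $\alpha$. Differentiating gives $L(-1)u=0$, whence $W(\alpha)\cong W$ by [Li]. Thus $J=0$.
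\end{proof}

\begin{lem}\label{core}
Let $U$ be pointed, $L$ a positive-definite even lattice, $H\subset D(U)\oplus D(L)$ an isotropic subgroup, and $I=H\cap D(U)$. Then $(U\otimes V_L)[H]$ and $U[I]$ have the same core.
\end{lem}

\begin{proof}
The abelian Lie algebra $\C\otimes L$ acts semisimply. Its commutant is $U[I]$, and its centralizer in weight one is $(\C\otimes L)\oplus U[I]_1$. So adding a Cartan subalgebra of $U[I]_1$ to $\C\otimes L$ gives a Cartan subalgebra, whose commutant is the core of $U[I]$.
\end{proof}

If $H\subset D(W)\oplus D(L)$ meets both summands trivially, then $H^\perp$ projects onto both summands. For a holomorphic theory we have $H=H^\perp$, and therefore
\begin{equation}\label{glue}
V=\bigoplus_{\beta\in D(W)}W(\beta)\otimes V_{L+\varphi(\beta)}
\end{equation}
for an anti-isometry $\varphi:D(W)\to D(L)$. Conversely, by (IV) and Lemma \ref{core}, every pointed $W$ with $W_1=0$ is the core of a holomorphic theory. From now on, {\em a core} means a pointed vertex operator algebra $W$ with $W_1=0$. By (I), the only core of central charge $0$ is $\C$.

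\begin{lem}\label{orb}
Let $V$ be as in (\ref{glue}) and let $\alpha\in D(W)$ be isotropic. Then $V$ has an inner cyclic orbifold with the same core as $W[\langle\alpha\rangle]$.
\end{lem}

\begin{proof}
Let $\alpha$ have order $n$, let $\lambda\in L^*$ represent $\varphi(\alpha)$, and set $\sigma=\exp(2\pi i\lambda_0)$. Then $\sigma$ has order $n$ and $V^\sigma=(W\otimes V_L)[H_0]$, where $H_0=\{(\beta,\varphi(\beta))\mid\beta\in\alpha^\perp\}$. The group $H'=H_0+\langle(\alpha,0)\rangle$ is isotropic. The quotients $H/H_0$ and $H'/H_0$ are complementary cyclic subgroups of order $n$ in $D(V^\sigma)$. So $(W\otimes V_L)[H']$ is the orbifold of $V$ by $\sigma$. Since $H'\cap D(W)=\langle\alpha\rangle$, Lemma \ref{core} finishes the proof.
\end{proof}

\section{Proof of the Theorems}

The main point is the following.

\begin{prop}\label{key}
Let $U$ be a core of central charge $c$ with $0<c\leq24$, and suppose that $D(U)$ is anisotropic. Then $c=24$ and $U$ is holomorphic.
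\end{prop}

\begin{proof}
Set $n=26-c\geq2$.

\medskip
Step 1: There is an even lattice $M$ of signature $(2,n)$ which has $D(M)\cong D(U)$ and contains a vector of norm $-2$.

The length of $D(U)$ is at most $3$, and $2-n\equiv c\pmod 8$. So (IV) provides a lattice with the required signature and discriminant form. It is a maximal even lattice because $D(U)$ is anisotropic. Its rational span is indefinite of dimension at least $4$, and so contains a vector of norm $-2$ by Meyer's theorem. Take for $M$ a maximal even lattice containing this vector. The maximal even lattices in a rational quadratic space form a single genus, so $D(M)\cong D(U)$.

\medskip
Step 2: There is a nonzero holomorphic modular form $\Psi$ of weight $k=n/2-1$ for the discriminant kernel of $O^+(M)$, with a multiplier system of finite order, and $\Psi$ has a zero.

By (II), the functions $f_\alpha=\eta^{c-24}\ch U(\alpha)$ are the components of a weakly holomorphic form of weight $1-n/2$ for the Weil representation of $D(M)$. Their Fourier coefficients $a_\alpha(m)$ are non-negative integers, because $c\leq24$. Since $U_1=0$,
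$$f_0=q^{-1}+(24-c)+O(q).$$
Borcherds' theorem ([B1, Theorem 13.3], [B2]) attaches to such a form a nonzero meromorphic modular form $\Psi$ of weight $a_0(0)/2=k$, with a multiplier system of finite order. Its divisor is supported on the hyperplanes $v^\perp$ with $v\in M$ of negative norm. Its order along $v^\perp$ is the sum of the $a_{xv}(x^2(v,v)/2)$ over those $x>0$ with $xv\in M^*$. Thus $\Psi$ is holomorphic, and it vanishes along $v^\perp$ when $(v,v)=-2$.

\medskip
Step 3: $M$ has Witt index $2$.

Suppose that the Witt index is at most $1$. We show that $\Psi$ is constant, contrary to Step 2. This is an instance of the principle that forms of singular weight are singular [Re]. We give a proof, because the usual one uses Fourier--Jacobi expansions and these require Witt index $2$.

Lift $\Psi$ to an automorphic form $\phi$ on $\Gamma\backslash\mathcal G$, where $\mathcal G$ is a finite cover of $SO^+(\R\otimes M)$ and $\Gamma$ is arithmetic. We claim that $\phi$ is square integrable. If $M$ is anisotropic the quotient is compact. Otherwise, each cusp gives a realization of the symmetric space as a tube domain $\{X+iY\}$ over an anisotropic Lorentzian lattice $M_1$ of rank $n$. A Siegel set at the cusp has $Y=tY_0$ with $t\geq1$, and with $X$ and $Y_0$ in compact sets. By the Koecher principle $\Psi$ is bounded there. So the integral of $|\Psi|^2(Y,Y)^{k-n}\,dX\,dY$ is dominated by a multiple of
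$$\int_1^\infty t^{2k-n-1}\,dt=\int_1^\infty t^{-3}\,dt ,$$
and the claim follows. By Harish-Chandra's theorem $\phi=\phi*\xi$ for a smooth, compactly supported $\xi$, so $\phi$ is a smooth vector in $L^2(\Gamma\backslash\mathcal G)$.

Write the complexified Lie algebra of $\mathcal G$ as $\mathfrak k\oplus\p^+\oplus\p^-$, so that holomorphy means $\p^-\phi=0$. Let $u$ be a polynomial in $\p^+$ without constant term. Its adjoint $u^*$ is a polynomial in $\p^-$ without constant term, and $\|u\phi\|^2=\langle\phi,u^*u\phi\rangle$. Hence
\begin{equation}\label{null}
\p^-u\phi=0\quad\text{implies}\quad u\phi=0 .
\end{equation}

If $n=2$ then $k=0$ and $\mathfrak k\phi=0$. So (\ref{null}) applies to every $u\in\p^+$, and $\Psi$ is constant. If $n\geq3$ then $M$ is isotropic by Meyer's theorem, and we may work in a tube domain. The wave operator $\Box$ is conformally covariant from weight $n/2-1$ to weight $n/2+1$. Thus $\Box\Psi$ is a holomorphic modular form, and its lift is $u\phi$ for a quadratic polynomial $u$ in $\p^+$. By (\ref{null}), $\Box\Psi=0$. The Fourier expansion of $\Psi$ is therefore supported on the vectors of norm $0$ in $\Q\otimes M_1$. The only such vector is $0$, so again $\Psi$ is constant.

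\medskip
Step 4: Conclusion.

A primitive isotropic vector $z$ of a maximal even lattice $M$ satisfies $(z,M)=\Z$, and so lies in a summand $\II_{1,1}$. Using this twice gives $M=\II_{1,1}^{\,2}\oplus P(-1)$, where $P$ is positive-definite of rank $24-c$ and $D(P)$ is anti-isometric to $D(U)$. If $c=24$ then $P=0$, and $U$ is holomorphic. If $c<24$, gluing $U$ to $V_P$ gives a holomorphic theory of central charge $24$ with core $U$ and Lie rank $24-c$. By (III), $U=V_K^g$ with $g\neq1$. The remaining eigenspaces of $g$ in $V_K$ are $U$-modules with positive integral weights, which contradicts the anisotropy of $D(U)$.
\end{proof}

\begin{coro}\label{one}
Let $W$ be a core of central charge $d$ with $0<d\leq24$. Then either $h(\alpha)=1$ for some $\alpha\in D(W)$, or $d=24$ and $W[I]$ is holomorphic with $W[I]_1=0$ for every maximal isotropic subgroup $I$.
\end{coro}

\begin{proof}
If no $h(\alpha)$ equals $1$, then $W[I]$ is a core. Its fusion group $I^\perp/I$ is anisotropic, so Proposition \ref{key} applies.
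\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $W$ be the core of $V$. If $d=0$ then $V$ is a lattice theory. If some $h(\alpha)$ equals $1$, then $W[\langle\alpha\rangle]_1\neq0$, and Lemma \ref{orb} gives an inner cyclic orbifold of smaller corank. By Corollary \ref{one} this step can be repeated until the corank is $0$.

In the remaining case $d=24$ and $X=W[I]$ is holomorphic with $X_1=0$. Apply Lemma \ref{orb} successively to a set of generators of $I$. The resulting theory has core $X$, and by (\ref{glue}) it is $X\otimes V_N$ with $N$ unimodular. By (II), $W$ is the fixed-point subalgebra of the character group of $I$.
\end{proof}

Next we describe how a core is built from a smaller one.

\begin{prop}\label{rec}
Let $W$ be a core of central charge $d$, and suppose that $h(\alpha)=1$. Let $U=W[\langle\alpha\rangle]$, and let $g$ generate the character group of $\langle\alpha\rangle$, so that $W=U^g$. Then:

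(a) $U_1$ is abelian of some dimension $r>0$, and $U=(W'\otimes V_K)[H]$. Here $W'$ is a core of central charge $d-r$, $K$ is a lattice of rank $r$ without roots, and $H$ is the graph of an anti-isometry between subgroups $H_1\subset D(W')$ and $H_2\subset D(K)$. The automorphism $g$ preserves $W'$ and $V_K$, and fixes no nonzero vector of $K$.

(b) $(1-g)H^\perp\subset H$. In particular, the anti-isometry in (a) maps $S_1=(1-g)D(W')$ onto $S_2=(1-g)D(K)$.

(c) $|D(K)|$ divides $|S_2|\det(1-g)$, the determinant being taken on $K$.

(d) The kernel of $\Aut U\to\Aut W'\times O(K)$ is the torus $T=\{\exp(2\pi ih_0)\mid h\in U_1\}$. The centralizer of $g$ in $T$ is finite, and every element of $Tg$ is conjugate to $g$.
\end{prop}

\begin{proof}
The Lie algebra $U_1$ is reductive and nonzero, and $U_1^g=W_1=0$. An automorphism of a nonzero semisimple Lie algebra has nonzero fixed points [BM], so $U_1$ is abelian. It is then the only Cartan subalgebra, and (a) follows from (I) and Lemma \ref{pointed}.

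Each irreducible $U$-module has the form $\bigoplus_jW(\beta+j\alpha)$, and this grading makes it $g$-stable. So $g$ acts trivially on $D(U)=H^\perp/H$. Since $H^\perp$ projects onto both $D(W')$ and $D(K)$, we obtain (b). Part (c) holds because $D(K)/S_2$ is a quotient of $K^*/(1-g)K^*$.

Let $K'\subset K^*$ be the preimage of $H_2$. As a module for the algebra generated by $W'$ and $U_1$, the space $U$ is a sum of inequivalent irreducible modules indexed by $K'$. An automorphism which is trivial on $W'$ and $U_1$ therefore acts by a character of $K'$, and so lies in $T$. Finally, $1-g$ is an isogeny of $T$, which gives the rest of (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We use induction on $d<24$, the case $d=0$ being trivial. Let $W$ be a core of central charge $d>0$. By Corollary \ref{one} it is as in Proposition \ref{rec}. By induction there are finitely many possibilities for $W'$, and $\Aut W'$ is finite. Parts (b) and (c) give $|D(K)|\leq2^r|D(W')|$. So there are finitely many possibilities for $K$, for $H$, and hence for $U$. By (d), $\Aut U/T$ is finite and the conjugacy class of $g$ depends only on $Tg$. Thus there are finitely many possibilities for $W=U^g$.

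The stabilizer of $\alpha$ has finite index in $\Aut W$. By the uniqueness in (II), each of its elements extends to an automorphism of $U$, and this extension commutes with $g$. By (d), the centralizer of $g$ in $\Aut U$ is finite. So $\Aut W$ is finite.

Finally, once $c$ and $W$ are fixed, so are the rank and determinant of $L$ in (\ref{glue}). This leaves finitely many pairs $(L,\varphi)$.
\end{proof}

For Theorem \ref{t3} we need the classes of $N/2N$ for $N=D_{12}^+=D_{12}\cup(D_{12}+(\frac12^{12}))$. A vector of $D_{12}$ can be modified by $(1^{12})\in2N$ so that it has $0$, $2$, $4$ or $6$ odd coordinates. Reducing modulo $2D_{12}$, we find that the minimal norm of its class, if the class is nonzero, is $4$, $2$, $4$ or $6$ respectively. Every other class contains a vector of shape $(\pm\frac12^{12})$ or $(\pm\frac32,\pm\frac12^{11})$, and has minimal norm $3$ or $5$.

\begin{proof}[Proof of Theorem \ref{t3}]
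Unimodular lattices without vectors of norm $1$ exist in ranks $8$, $12$ and $14,\dots,21$ [CS, Chapter 16]. Adding copies of $E_8$, we get them in all ranks $\geq14$. By (V) all the values listed in (a) occur. It remains to show that a core $W$ of central charge $0<d\leq13$ is isomorphic to $E$, $F$ or $G$. We use induction on $d$ and, for fixed $d$, on $|D(W)|$.

If $D(W)$ has length less than $24-d$, then by (IV) $W$ is the core of a holomorphic theory of central charge $24$, and (III) applies. We may therefore assume that for some prime $p$ the $p$-torsion of $D(W)$ has dimension at least $11$. Choose an isotropic $\alpha$ of order $p$, and write $W=U^g$ with $U=W[\langle\alpha\rangle]$. As in the proof of Proposition \ref{rec}, $g$ acts trivially on $D(U)$. If $U_1=0$, then $U$ is $E$, $F$ or $G$ by induction, and this contradicts the faithfulness in (III). So, after replacing $\alpha$ by a multiple, Proposition \ref{rec} applies. By induction $W'$ is $\C$, $E$, $F$ or $G$.

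Since $g$ has order $p$, we know that $p-1$ divides $r$ and that $\det(1-g)=p^{r/(p-1)}$. Also $|D(W)|=p^2|D(W')||D(K)|/|H|^2$, and $|S_2|$ divides $|H|$. By Proposition \ref{rec}(c),
$$|D(W)|\quad\text{divides}\quad p^{2+r/(p-1)}\,|D(W')| .$$
If $p$ is odd then $r$ is even, so $W'$ is $\C$ or $E$, and the $p$-part of the right side is at most $p^8$. If $p=2$ and $W'=G$ then $r=1$, and the $2$-part is $2^3$. Both are impossible. Thus $p=2$, $g=-1$ on $K$, $S_2=2D(K)$, and three cases remain. Because $U_1=\C\otimes K$, we have
\begin{equation}\label{noroot}
h(x)+(v,v)/2\neq1\qquad\text{whenever }(x,v+K)\in H\text{ and }v\neq0 .
\end{equation}

\medskip
Case 1: $W'=\C$. Here $U=V_K$ and $2K^*\subset K$, and $W\cong V_K^+$ by Proposition \ref{rec}(d). The lattice $\sqrt2K^*$ is integral, with dual $K/\sqrt2$. Its discriminant group is the $\F_2$-space $K/2K^*$, and the bilinear form on it is alternating because $K$ is even. A Lagrangian subspace gives a unimodular lattice $N$ with
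$$\sqrt2N\subset K\subset N/\sqrt2 .$$
Since $K$ has no roots, $N$ has no vectors of norm $1$. So $N$ is $E_8$ or $D_{12}^+$ [CS, Chapter 16]. In both lattices every nonzero class of $N/2N$ of norm divisible by $4$ contains a vector of norm $4$. As $K$ is even and has no roots, $K=\sqrt2N$. Thus $W\cong E$ or $F$.

\medskip
Case 2: $W'=F$. Here $r=1$, and $K$ is spanned by a vector of norm $2m$ with $m\geq2$. The group $S_2$ is cyclic of order $m$, generated by a vector $v$ with $(v,v)/2=1/m$. Since $D(F)$ has exponent $4$, $m$ is $2$ or $4$. Let $x\in S_1$ correspond to $v$. Then $h(x)\equiv1-1/m\pmod\Z$, while $h(x)\neq1-1/m$ by (\ref{noroot}). By (V), the weights of the irreducible $F$-modules are $0,\frac12,\frac34,1,\frac54,\frac32$. So $m=2$ and $x=(\lambda,\pm)$, where $\lambda$ has six odd coordinates.

Let $y=(\mu,+)$, where $\mu$ is a root whose support contains exactly one of these six positions. Then $\lambda+\mu$ also has six odd coordinates. So $h(y)=\frac12$ and $h(x)=h(x+y)=\frac32$, whence $b(x,y)\neq0$. The fixed points of $g$ on $D(F)$ form the group $S_1^\perp$, and $S_1=\{0,x\}$. Therefore $gy=x+y$. This is impossible, since automorphisms preserve conformal weights.

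\medskip
Case 3: $W'=E$. Here $1\leq r\leq5$. Let $\tilde K=K+2K^*$ and $K'$ be the preimages in $K^*$ of $S_2$ and $H_2$. Since $D(E)$ has exponent $2$, we have $2K'\subset K$ and $(1-g)^2=0$ on $D(E)$. Thus $S_1\subset S_1^\perp$, so $\tilde K$ is integral. Every nonsingular element of $D(E)$ has weight $\frac12$, so by (\ref{noroot}) $K'$ has no vectors of norm $1$.

Let $J$ be a maximal integral lattice containing $\tilde K$. Then $2J^*\subset2\tilde K^*\subset K\subset J$. The norm induces a homomorphism $J^*/J\to\frac12\Z/\Z$, which is injective by maximality. So $\det J\leq2$, and as $r\leq5$, $J$ is $\Z^r$ or $\Z^{r-1}\oplus A_1$. In the second case $2J^*$ contains a root, which is excluded. Hence $J=\Z^r$, and we have binary codes
$$B=2\tilde K^*/2\Z^r\ \subset\ A=K/2\Z^r .$$
Since $K$ is even and has no roots, every nonzero word of $A$ has weight $4$. As $r\leq5$, there is at most one such word. Since $\tilde K$ has no vectors of norm $1$, the support of $B$ contains every coordinate. It follows that $r=4$ and $A=B=\{0000,1111\}$, that is, $\tilde K=D_4$ and $K=2D_4^*$. Now $D_4\subset K'\subset D_4^*$, and every nontrivial coset of $D_4$ in $D_4^*$ contains a vector of norm $1$. So $K'=D_4$.

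Thus $H$ is the graph of an isomorphism from a totally singular plane of $D(E)$ onto $D_4/2D_4^*$. By Witt's theorem and (III), $H$ is unique up to $\Aut E$. Moreover $H$ determines the action of $g$ on $D(E)$: given $x$, choose $y$ with $(x,y)\in H^\perp$, and use $(x-gx,2y)\in H$. By (III) this determines $g$ on $E$, and by Proposition \ref{rec}(d) it determines $g$ up to conjugacy in $\Aut U$. So at most one core arises in this way, and it has $d=12$.

Finally, $F$ does arise in this way. The class $\lambda$ of $(1^4,0^8)$ contains exactly $8$ vectors of norm $4$. Hence $\alpha=(\lambda,+)\in D(F)$ has order $2$ and weight $1$, and gives $r=4$. The corresponding $W'$ has central charge $8$, and is $E$ by induction. So $W\cong F$.
\end{proof}

\section{Some complements}

For $d\leq21$ the recursion of Proposition \ref{rec} can be replaced by a single appeal to Schellekens' list.

\begin{prop}
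Let $W$ be a core of central charge $d\leq21$. Then there are a holomorphic theory $X$ of central charge $24$ and a lattice subalgebra $V_P\subset X$ of rank $24-d$ such that $W$ is the fixed-point subalgebra of a finite abelian group acting on the commutant of $V_P$.
\end{prop}

\begin{proof}
Let $I\subset D(W)$ be maximal isotropic. By (IV) the anisotropic form $I^\perp/I$ is realized by a maximal even lattice of signature $(2,26-d)$. Its rank is at least $7$, so it has Witt index $2$ by Meyer's theorem. As in Step 4 above, it equals $\II_{1,1}^{\,2}\oplus P(-1)$. Gluing $W[I]$ to $V_P$ gives $X$, and the group is the character group of $I$.
\end{proof}

In view of (III) and Theorem \ref{t3}, one might hope that every core of central charge less than $24$ is a fixed-point subalgebra of a lattice theory. This is false.

\begin{prop}
There is a core of central charge $23$ which is not contained in any lattice theory with the same Virasoro element.
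\end{prop}

\begin{proof}
Let $N=A_{15}^+$, a unimodular lattice whose minimal vectors are the roots of $A_{15}$, and let $Y=V_{\sqrt2N}^+$. Reduction modulo $2$ identifies the image of $A_{15}$ in $N/2N$ with the even weight code $C$ of length $16$, taken modulo the all-ones word. With the form $\mathrm{wt}/4$ modulo $\Z$, this is a quadratic space of dimension $14$ and plus type. The roots correspond to the words of weight $2$.

Label the coordinates by $16$ distinct points of $\F_2^2\oplus\F_2^2\oplus\F_2^2$: the nine nonzero points of the three summands, and the seven nonzero points of a three-dimensional subspace of $\{(a,a',a+a')\}$. A linear functional which is nonzero on exactly $j$ summands gives a word of weight $2j$ or $2j+4$. These words therefore form a subspace $B\subset C$ which is an orthogonal sum of three anisotropic planes. So $B^\perp$ is non-degenerate of dimension $8$ and minus type. It contains no word of weight $2$, because the $16$ points are distinct.

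Choose an anisotropic plane $\Pi\subset D(E)$. Then $\Pi^\perp$ is isometric to $B^\perp$. By (V) we can lift $B^\perp$ to a subgroup of $D(Y)$, and the nonzero elements of this subgroup have weight at least $1$. Let $H$ be the graph of an isometry from $\Pi^\perp$ onto it. Then $W=(E\otimes Y)[H]$ is a core of central charge $23$.

A lattice theory containing $W$ with the same Virasoro element would be $(E\otimes Y)[I]$ for some isotropic $I\supset H$. The weights of $E$-modules lie in $\frac12\Z$, whereas the twisted-type $Y$-modules have weights $\frac{15}{16}$ and $\frac{23}{16}$. So $I$ is orthogonal to $(0,\chi)$, and $I'=I+\langle(0,\chi)\rangle$ is isotropic. Now $(E\otimes Y)[I']$ is an extension of $E\otimes V_{\sqrt2N}$. The group $I'\cap D(E)$ is isotropic and orthogonal to $H$, so it lies in $\Pi$ and is zero. By Lemma \ref{core} the extension has core $E$, and hence Lie rank $15$. But it contains a lattice theory of rank $23$, a contradiction.
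\end{proof}

It is conjectured that all holomorphic theories are unitary (see [CC]). Our last result, unlike the others, depends on the recent preprint [O], which proves that a unitary, strongly rational vertex operator algebra is completely unitary. We combine this with the theorem of [CGGH] that a simple extension of CFT-type of a completely unitary vertex operator algebra is unitary.

\begin{coro}
Granting the theorem of {\rm [O]} just quoted, every holomorphic theory of corank less than $24$ is unitary.
\end{coro}

\begin{proof}
By (\ref{glue}) and the two quoted results, it suffices to show that every core $W$ of central charge $d<24$ is unitary. We use induction on $d$ and the notation of Proposition \ref{rec}. Since $W'\otimes V_K$ is unitary, so is its extension $U$. The linear algebraic group $\Aut U$ is closed under adjoints, so its unitary elements form a maximal compact subgroup. As $g$ has finite order, it is conjugate to a unitary automorphism. Hence $W=U^g$ is unitary.
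\end{proof}

\end{document}
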